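# Tree Exploration without a Coordinator, but with a Regularizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2004, Fraigniaud, Gąsieniec, Kowalski and Pelc introduced collective tree exploration, in which $k$ agents start at the root of an unknown tree with $n$ nodes and depth $D$ and must visit all of it. They gave an $O(k/\log k)$-competitive algorithm for agents that communicate only through whiteboards at the nodes. For agents with unrestricted communication, the ratio has since been reduced to $O(\log^2 k)$. For whiteboards the original bound has remained the best known, and Cosson and Massoulié conjectured an exponential gap between the two models. We show that regularization on an evolving tree can be carried out by agents that have no shared picture of the tree. This gives a deterministic whiteboard algorithm that makes $2n+O(kD\log^2k)$ moves under every asynchronous schedule and takes $2n/k+O(D\log^2 k)$ synchronous rounds. The asynchronous bound matches a lower bound that holds even with unrestricted communication. It therefore determines the asynchronous competitive ratio up to a constant factor and refutes the conjecture.

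## 1. Introduction

**Our results.** We give a deterministic $O(\log^2k)$-competitive algorithm for collective tree exploration with whiteboards, also called the distributed or write-read model. The best previous ratio was $O(k/\log k)$, both for synchronous agents [FGKP06] and for asynchronous agents [CM25]. Our algorithm makes $2n+O(kD\log^2k)$ moves, whereas the best previous bound of this form was $2n+O(k2^kD)$ [CM25]. For asynchronous agents, our ratio and our additive term are both optimal up to constant factors.

**Problem definition.** Let $T$ be a tree with root $r$, $n$ nodes and depth $D\ge1$. A team of $k\ge2$ distinguishable agents starts at $r$. The agents know $k$ and nothing about $T$. Every node has a whiteboard, initially empty. As in [FGKP06, CM25], the whiteboards and the agents' memories are unbounded.

In the *asynchronous* model, an omniscient adversary activates one agent at a time. The activated agent sees the edges at its node, and knows by which of them it arrived. It reads and writes the local whiteboard and then crosses one edge. It cannot use the whiteboard at the other end until it is activated again. A node is *visited* once an agent has been activated there. The cost is the number of moves, and an algorithm is $c$-competitive if its cost is always at most $c\,(n+kD)$.

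In the *synchronous* model, every agent may move, write and read once per round. The cost is the number of rounds. The offline optimum is $\Theta(n/k+D)$, and an algorithm is $c$-competitive if its cost is always at most $c\,(n/k+D)$.

Some papers stop counting when the last node is visited. Our bounds also cover the return trip: an agent halts only at the root, and only after all nodes have been visited.

### 1.1. Motivation and past work

Collective exploration asks how well depth-first search can be parallelized when workers must travel to their work. Fraigniaud et al. [FGKP06] posed the question both for unrestricted communication and for whiteboards. Their $O(k/\log k)$ upper bound applies to both. Dynia et al. [DLS07] proved a lower bound of $\Omega(\log k/\log\log k)$.

With unrestricted communication, Cosson [Cos24] improved on $k/\log k$ by means of a tree-mining game. Cosson and Massoulié then obtained the ratios $O(\sqrt k)$ [CM24] and $O(\log^2k)$ [CM26]. The latter algorithm makes $2n+O(kD\log^2k)$ asynchronous moves. Both of their algorithms rely on a coordinator that sees the whole explored tree and solves an optimization problem on it.

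With whiteboards, progress has concerned additive guarantees and very large teams. The known synchronous running times include $2n/k+O((D+k)^k)$ [BCGX11], $2n/k+O(D^2\log k)$ [CMV23], and $O(D)$ when $k\ge Dn^{1+\varepsilon}$ [DDKPU15]. None of these improves the competitive ratio as a function of $k$. Cosson and Massoulié [CM25] gave the asynchronous bounds quoted above. They also proved an asynchronous lower bound of $\Omega(\log^2k)$, using [BCR23].

**Connections with other problems.** The whiteboard algorithm of [CM25] is built on deterministic layered graph traversal, whose competitive ratio is exponential in the width. The randomized ratio of that problem is only quadratic [BCR22]. The authors of [CM25] proposed that communication plays the role in exploration that randomness plays in online algorithms. On this basis they conjectured an exponential gap between distributed and centralized exploration. Our result shows that the asynchronous gap is at most a constant factor, and that both synchronous ratios lie between $\Omega(\log k/\log\log k)$ and $O(\log^2k)$.

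### 1.2. Our methods

We start from the approach of Bubeck, Coester and Rabani [BCR22] to layered graph traversal. They keep a fractional mass on the leaves of an evolving tree and steer it with a multiscale regularizer. They treat the deletion of a leaf as growth of its edge to infinity, and they use a potential to charge movement to growth. We follow this plan. In place of their entropic mirror descent we use the minimizer of the power (Tsallis) regularizer, which was introduced for exploration in [CM26]. Rounding by thresholds, and keeping masses bounded away from zero, are ideas from [Cos24, CM24, CM26].

The new difficulty is that there is no single evolving tree. Each whiteboard has its own outdated picture, and the adversary may delay indefinitely any agent that carries news.

**The token game.** We isolate this difficulty in a game, defined in Section 2. The nodes of $T$ are processors that pass $k$ tokens to one another, and information travels only on tokens.

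**Theorem 1.1.** *A valid strategy for the token game with cost at most $M$ on $T$ yields a whiteboard algorithm that explores $T$ in at most $M$ asynchronous moves, and in at most $M/k+D+3$ synchronous rounds.*

**Algorithm for the token game.** A token moving up reports a number, the *resistance* of the subtree it leaves. A token moving down carries a function, the *supply*, which specifies how much mass the subtree deserves for each possible value of its resistance. Each node routes tokens by comparing token counts with these masses.

Resistances and supplies only increase, so outdated information always errs in the same direction. Monotonicity is a classical tool for proving that asynchronous iterations converge [Ber82]. To turn it into a sharp bound on movement we need two further ingredients. The first is a potential that is itself monotone in the available information. The second is a local rounding rule under which a token can oscillate cheaply on an edge only if some ancestor has just lost a branch. The lost branch pays for the oscillation.

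**Theorem 1.2.** *The token game has a valid deterministic strategy of cost $2n+O(kD\log^2k)$.*

Together with the lower bound of [CM25], these theorems give our main result.

**Theorem 1.3.** *There is a deterministic whiteboard algorithm that explores every tree in $2n+O(kD\log^2k)$ asynchronous moves, and in $2n/k+O(D\log^2k)$ synchronous rounds. The deterministic competitive ratio of asynchronous exploration with whiteboards is $\Theta(\log^2k)$.*

The proof of the upper bounds uses no external results.

### 1.3. Organization

Section 2 defines and solves the token game. Section 3 explains where the algorithm and the potential come from, and is not needed for the proofs. Section 4 transfers the result to exploration.

## 2. The Token Game

Each node of $T$ is a processor. It knows $k$, its incident edges, and which of them, if any, leads to its parent. Each edge has two first-in-first-out queues, one for each direction. Initially $k$ tokens wait in an input queue at the root.

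In a *step*, the adversary chooses a nonempty queue and delivers its first token. The receiving node must at once send the token along an incident edge, with a finite message attached. The root may instead *retire* the token. A node is *visited* once it has taken a step. The cost is the number of times a token is sent along an edge.

A strategy is *valid* if all nodes have been visited when the first token is retired, and no token is sent from a parent to a child after that.

Throughout, let
$$q=\lceil\log_2(8k)\rceil .$$
Then $q\ge4$ and $(8k)^{1/q}\le2$. The following is a precise form of Theorem 1.2.

**Theorem 2.1.** *There is a valid deterministic strategy whose cost in every play is at most $2(n-1)+620\,kDq^2$.*

### 2.1. Additional notation

We write $h_v$ for the depth of $v$, and $t^+=\max\{t,0\}$.

A *view* is a finite list $G$ of non-negative reals. Its *supply* $S_G:[0,\infty)\to(0,k]$ is defined recursively. The empty view has supply identically $k$. If $H=(G,g)$ is obtained by appending $g$ to $G$, put
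$$\theta(\rho)=\frac1{1+g(1+\rho)^q},\qquad R(\rho)=(1+\rho)\,\theta(\rho)^{1/q},\qquad S_H(\rho)=\theta(\rho)\,S_G(R(\rho)).\tag{1}$$
Equivalently, $R(\rho)=((1+\rho)^{-q}+g)^{-1/q}$. Differentiation gives
$$(1+\rho)\,\theta'=-q\,\theta(1-\theta),\qquad R'=\theta^{1+1/q}.\tag{2}$$

A view is *trivial* if all its entries are zero, in which case its supply is identically $k$. We write $G\preceq G'$, and call $G'$ *more recent*, if the two views have equal length and each entry of $G'$ is at most the corresponding entry of $G$.

Define two normalized elasticities,
$$e_G(\rho)=-\frac{\rho\,S_G'(\rho)}{q\,S_G(\rho)},\qquad \tilde e_G(\rho)=-\frac{(1+\rho)\,S_G'(\rho)}{q\,S_G(\rho)}.$$
For $H=(G,g)$, equations (1) and (2) give
$$\tilde e_H(\rho)=1-\theta+\theta\,e_G(R).\tag{3}$$

**Lemma 2.2.**

*(a) We have $0\le e_G\le\tilde e_G\le1$, and $e_G$ is non-decreasing. In particular, $S_G(\rho)$ is non-increasing and $(1+\rho)^qS_G(\rho)$ is non-decreasing.*

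*(b) Replacing $G$ by a more recent view does not decrease $S_G$, $e_G+\ln S_G$ or $\tilde e_G+\ln S_G$ at any point.*

*(c) If $G$ is non-trivial and its nonzero entries are at least $D^{-q}$, then $S_G(\rho)\le k\,(D/(1+\rho))^q$. In particular, $S_G(\rho)<1/8$ for $\rho\ge2D$.*

*Proof.* We use induction on the length of the view. The empty view is immediate, so let $H=(G,g)$.

(a) By (3), $1-\tilde e_H=\theta\,(1-e_G(R))$. This lies in $[0,1]$. It is non-increasing, because $\theta$ is non-increasing and $R$ is increasing. Now use $e_H=\frac{\rho}{1+\rho}\tilde e_H$.

(b) Fix $\rho$. By (1) and (3),
$$\tilde e_H+\ln S_H=1-\theta+\ln\theta+\theta\,(e_G+\ln S_G)(R)+(1-\theta)\ln S_G(R).$$
So making $G$ more recent, with $g$ fixed, decreases neither this quantity nor $S_H$.

Next fix $G$ and decrease $g$. This increases $u=\ln\theta$, and $\ln R=\ln(1+\rho)+u/q$. By (a),
$$\frac{d\ln S_H}{du}=1-e_G(R)\ge0,\qquad \frac{d\tilde e_H}{du}=-\theta\,(1-e_G(R))+\frac{\theta R\,e_G'(R)}q\ge-(1-e_G(R)).$$
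So again neither $S_H$ nor $\tilde e_H+\ln S_H$ decreases. The remaining claim follows from
$$e_H+\ln S_H=\tfrac{\rho}{1+\rho}(\tilde e_H+\ln S_H)+\tfrac1{1+\rho}\ln S_H .$$

(c) By (1), $(1+\rho)^qS_H(\rho)=R^qS_G(R)$. If $g>0$, this is at most $k/g\le kD^q$. If $g=0$, then $G$ is non-trivial, and it is at most $kD^q$ by induction. The last claim uses $2^q\ge8k$. ∎

### 2.2. The algorithm

Each node $v$ stores a view $G_v$, which is empty at the root. A node other than the root also stores a number $Y_v$. It receives both from its parent in its first step.

For each child $c$, node $v$ stores two further quantities, both initially $0$:

- the last report $\rho_{vc}\in[0,\infty]$ received from $c$;
- the number $x_{vc}$ of tokens sent to $c$, minus the number received from $c$.

The child $c$ is *live* if $\rho_{vc}<\infty$. Let $L_v$ be the set of live children, and define
$$R_v=\Big(\sum_{c\in L_v}(1+\rho_{vc})^{-q}\Big)^{-1/q},\qquad X_v=S_{G_v}(R_v),\qquad x_v=\sum_{c\text{ child of }v}x_{vc}.$$
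If $L_v$ is empty, then $R_v=\infty$ and $X_v$ is not used. For $c\in L_v$, let
$$G_{vc}=\Big(G_v,\sum_{d\in L_v\setminus\{c\}}(1+\rho_{vd})^{-q}\Big),\qquad X_{vc}=S_{G_{vc}}(\rho_{vc}).$$
By (1),
$$X_{vc}=X_v\Big(\frac{R_v}{1+\rho_{vc}}\Big)^q,\qquad \sum_{c\in L_v}X_{vc}=X_v.\tag{4}$$

A step of $v$ begins with an *update*. A token from the parent carries a pair, which overwrites $(G_v,Y_v)$. A token from a child $c$ carries a report, which overwrites $\rho_{vc}$, and $x_{vc}$ is decremented. A token from the input queue changes nothing. Then $v$ applies the first of the following rules that fits.

**Deadend step.** If $v$ has no live child, it sends the token to its parent with report $\infty$. The root retires the token instead.

**Up step.** If $v\ne r$ and
$$x_v-X_v\ge\tfrac12\qquad\text{or}\qquad\Big(x_v-X_v\ge\tfrac14\ \text{ and }\ Y_v-X_v\ge\tfrac14\Big),$$
then $v$ sends the token to its parent with the report
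$$\max\{\rho\in[0,R_v]:S_{G_v}(\rho)\ge\tfrac14\}.$$

**Down step.** Otherwise, $v$ picks a live child $c$ minimizing $x_{vc}-X_{vc}$, with ties broken in a fixed order. It sends the token to $c$ with the pair $(G_{vc},X_{vc})$ and increments $x_{vc}$.

Since $q$ is an integer, all finite numbers that occur are real algebraic. They can therefore be encoded finitely and compared exactly.

The strategy is valid. Indeed, by induction from the leaves, a node takes a deadend step only when every node in its subtree has been visited and has no live child. A node without a live child takes only deadend steps from then on.

### 2.3. Competitive analysis

Fix a finite play. The value of a variable *at* a step means its value after the update and before the token is sent.

We first bound the traffic on each edge by the variation of its mass plus the number of certain exceptional messages. We then pay for both terms with a potential.

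#### 2.3.1. Messages and invariants

On each edge, number the down messages $1,2,\dots$, and separately number the up messages. Write $\#a$ for the number of a message $a$. Its *predecessor* $a^-$ is the last message that its sender had received on that edge when it sent $a$. Every up message has a predecessor. If a down message has none, put $\#a^-=0$. An up message is *finite* if its report is finite.

We give each down message and each finite up message a view, a value and a load, all evaluated at the step that sends it.

| Message | View $G(\cdot)$ | Value $\rho(\cdot)$ | Load $\ell(\cdot)$ |
|---|---|---|---|
| down message from $v$ to $c$ | $G_{vc}$ | $\rho_{vc}$ | $x_{vc}$ |
| finite up message from $v$ | $G_v$ | its report | $x_v$ |

The *mass* of such a message is $m=S_G(\rho)$, and its *excess* is $z=\ell-m$.

We use $a$ for down messages and $b$ for finite up messages. We have $G(b)=G(b^-)$. Also $\rho(a)=\rho(a^-)$, or $\rho(a)=0$ if $a$ has no predecessor. Define
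$$\operatorname{drop}(b)=m(b^-)-m(b),\qquad \operatorname{rise}(a)=m(a)-m(a^-),$$
with the convention $m(a^-)=1/4$ if $a$ has no predecessor.

Every step of a non-root node receives one token and sends one. Hence
$$\ell(a)=\#a-1-\#a^-,\qquad \ell(b)=\#b^--\#b.\tag{5}$$
Consider a step of $v\ne r$. Let $a_*$ be the last message that $v$ has received from its parent, and let $J$ be the number of up messages that $v$ sent in earlier steps. Then $Y_v=m(a_*)$ and $x_v=\#a_*-1-J$, so
$$\ell(a_*)-x_v=J-\#a_*^-\ \ge0.\tag{6}$$

**Lemma 2.3.** *The algorithm is well defined, and the following hold.*

*(a) The values $\rho_{vc}$ and $R_v$ never decrease, and the views $G_v$ and $G_{vc}$ only become more recent. If $c$ is live, then $1+\rho_{vc}\le D-h_v$.*

*(b) Every down message $a$, sent from $v$ to $c$, has $z(a)<1/2$. If $z(a)\ge1/4$, then at that step*
$$v\ne r,\qquad L_v=\{c\},\qquad x_v=\ell(a),\qquad X_v=m(a),\qquad Y_v-X_v<\tfrac14,$$
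*and both sides of (6) are zero.*

*(c) Every finite up message $b$ has $m(b)\ge1/4$ and $z(b)\ge1/4$. Moreover, $z(b)\ge1/2$ or $\operatorname{drop}(b)\ge1/4$.*

*Proof.* We use induction on the steps. The counter $x_{vd}$ equals the number of tokens in the queues of the edge $vd$ and below it. So $x_{vd}\ge0$, and $x_r\le k-1$ at every step of the root.

(b) At a down step, $x_v-X_v<1/2$. At the root we even have $x_r-X_r\le-1$. By (4),
$$x_v-X_v=\sum_{d\in L_v}(x_{vd}-X_{vd})+\sum_{d\notin L_v}x_{vd}.$$
Suppose that $z(a)\ge1/4$. Every term of the first sum is at least $z(a)$, so that sum has only one term. The second sum is a non-negative integer below $1/4$, so it vanishes. Thus $x_v=\ell(a)$, $X_v=m(a)$, $z(a)<1/2$ and $v\ne r$. Since the up rule did not apply, $Y_v-X_v<1/4$. Finally, $z(a_*)<1/2$ by induction, so the integer in (6) satisfies
$$\ell(a_*)-x_v<(Y_v+\tfrac12)-(X_v+\tfrac14)<\tfrac12 .$$

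(c) At an up step, $x_v>X_v>0$, so $x_v\ge1$. By (6), $\ell(a_*)\ge1$. Hence $S_{G_v}(0)\ge m(a_*)>1/2$, and the report is well defined. By continuity, $m(b)=\max\{X_v,1/4\}$. If $X_v\ge1/4$, the claims restate the up rule. Otherwise $z(b)=x_v-1/4\ge3/4$.

(a) Suppose that the reports and views sent so far on each edge are monotone. Then so are the stored ones, and hence so are $R_v$ and $G_{vc}$. By Lemma 2.2(b), the set that defines a finite report only grows with time. So the next message also respects monotonicity. A finite report of $c$ is at most $R_c$. This is at most $1+\rho_{cd}\le D-h_c$ for any live child $d$ of $c$, which gives the last claim. ∎

By part (a), Lemma 2.2(c) applies to every non-trivial view in the play. Part (a) and Lemma 2.2 also show that all drops are non-negative, and that $\operatorname{rise}(a)\ge0$ whenever $a$ has a predecessor. Since $\rho(a_*)\le R_v$, we have
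$$Y_v\ge X_v\tag{7}$$
at every up or down step of a non-root node $v$.

#### 2.3.2. Traffic on one edge

Call a down message $a$ *bad* if $z(a)\ge1/4$ and $\operatorname{rise}(a)<1/4$. Let $B_{vc}$ be the number of bad messages on the edge $vc$.

Suppose that the edge $vc$ carries some message. Start from its last down message and take predecessors repeatedly. This produces the *chain*
$$a_1,b_1,a_2,\dots,b_{N-1},a_N,\qquad b_i^-=a_i,\quad a_{i+1}^-=b_i,$$
where $a_1$ has no predecessor. Each $b_i$ is finite, since tokens are sent only to live children. Define
$$V_{vc}=\sum_{i<N}\operatorname{drop}(b_i)+\big(m(a_N)-\tfrac14\big)^+ .$$
For an edge without messages, put $V_{vc}=0$.

**Lemma 2.4.** *The edge $vc$ carries at most $1+8V_{vc}+B_{vc}$ down messages.*

*Proof.* For $i<N$, let $n_i=\#b_i-\#a_i^-\ge1$. By (5),
$$n_i=1+\ell(a_i)-\ell(b_i)=1+z(a_i)-z(b_i)+\operatorname{drop}(b_i).$$

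If $n_i\ge2$, Lemma 2.3 gives $\operatorname{drop}(b_i)>n_i-5/4\ge n_i/4$.

If $n_i=1$ and $\operatorname{drop}(b_i)<1/4$, then $z(b_i)\ge1/2$. Hence $z(a_i)=z(b_i)-\operatorname{drop}(b_i)>1/4$, so either $a_i$ is bad or $\operatorname{rise}(a_i)\ge1/4$.

When $N\ge2$, all rises in the chain are non-negative, including the first because $m(a_1)\ge m(b_1)\ge1/4$. So in every case
$$n_i\le4\operatorname{drop}(b_i)+4\operatorname{rise}(a_i)+\mathbf 1[a_i\text{ is bad}].$$
For $N\ge2$ the rises of $a_1,\dots,a_N$ telescope to $V_{vc}$. Thus $\sum_{i<N}\operatorname{rise}(a_i)\le V_{vc}$.

If $\ell(a_N)\ge1$, then $m(a_N)-1/4>\ell(a_N)-3/4\ge\ell(a_N)/4$. So in all cases $\ell(a_N)\le4(m(a_N)-1/4)^+$. Substituting these bounds into
$$\#a_N=1+\ell(a_N)+\sum_{i<N}n_i$$
proves the lemma. ∎

#### 2.3.3. Bad messages and merges

A node *merges* at the step whose update reduces its number of live children from two to one. This happens at most once per node. We now trace every bad message to a merge.

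A bad message $a$ has $\ell(a)\ge1$, hence $m(a)>1/2$. It therefore has a predecessor. Its *window* is the interval of steps $[s,t]$, where its sender receives $a^-$ at step $s$ and sends $a$ at step $t$.

**Lemma 2.5.** *Let $a$ be a bad message from $v$ to $c$ with window $[s,t]$. Then $v$ sends nothing to $c$ during $[s,t)$, and $\rho_{vc}=\rho(a)$ throughout $[s,t]$. Moreover, one of the following holds.*

*(i) The node $v$ merges at a step in $(s,t]$.*

*(ii) We have $L_v=\{c\}$ throughout $[s,t]$, and the edge above $v$ carries a bad message of value $\rho(a)+1$ whose window is contained in $[s,t]$.*

*Proof.* Let $b=a^-$. By (5) and Lemma 2.3,
$$0\le\#a-1-\#b^-=\ell(a)-\ell(b)=z(a)-z(b)+\operatorname{rise}(a)<\tfrac12 .$$
So $\ell(a)=\ell(b)$, and $b^-$ is the down message immediately before $a$. It was sent before step $s$, so $v$ sends nothing to $c$ during $[s,t)$. By the definition of $a^-$, nothing arrives from $c$ during $(s,t]$. Hence, throughout $[s,t]$, we have $\rho_{vc}=\rho(a)$, and Lemma 2.2(b) gives
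$$X_{vc}\ge m(b)\ge\tfrac14.\tag{8}$$

Assume that (i) fails. By Lemma 2.3(b), $L_v=\{c\}$ at step $t$, and hence throughout $[s,t]$. Let $a_*$ be the last message that $v$ has received from its parent by step $t$. Both sides of (6) vanish at step $t$. This means:

> (∗) Every up message that $v$ sent before step $t$ reached the parent by the time $a_*$ was sent.

We claim that $s<t$. Suppose that $s=t$, and let $s'$ be the previous step of $v$. The update at $t$ only records a finite report from $c$. So $G_v$, $Y_v$ and $L_v$ are the same at $s'$ and $t$, and $a_*$ arrived no later than $s'$. By (∗), step $s'$ is a down step. Its message goes to $c$, so it is $b^-$.

It follows that $G(a)=G(b^-)=G(b)$. Hence $m(b)=m(a)$ and $z(b)=z(a)<1/2$. By Lemma 2.3(c), $\operatorname{drop}(b)\ge1/4$. At step $s'$ we have $X_v=m(b^-)$, so (7) gives
$$Y_v\ge m(b^-)\ge m(a)+\tfrac14 .$$
This contradicts Lemma 2.3(b) at step $t$, and the claim follows.

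Every step of $v$ in $[s,t)$ is an up step, since $c$ is the only live child and is sent nothing. Let $b_*$ be the message of the last such step. At that step $X_v=X_{vc}$, so (8) gives
$$\rho(b_*)=R_v=\rho(a)+1,\qquad m(b_*)\ge m(b).$$
By (∗), $a_*^-=b_*$. Evaluating at step $t$, we get
$$\ell(a_*)=x_v=\ell(a),\qquad m(a_*)=S_{G_v}(\rho(a)+1)=X_v=m(a).$$
Thus $z(a_*)=z(a)$ and $\operatorname{rise}(a_*)\le\operatorname{rise}(a)$, so $a_*$ is bad. Its window starts after $b_*$ is sent and ends before $t$. ∎

**Lemma 2.6.** *The bad messages can be assigned to nodes so that the following holds. If $w$ is assigned $\mu_w>0$ messages, then $w$ merges. At the merge, $w$ has already received a report from the surviving child $c$, and $\mu_w\le1+\rho_{wc}$.*

*Proof.* Given a bad message $a$, apply Lemma 2.5 repeatedly, moving toward the root. The root sends no bad message, so after some number $j\ge0$ of moves we reach case (i) at a node $w$. Assign $a$ to $w$.

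Let $\tau$ be the step at which $w$ merges. It lies in all the windows encountered, and strictly after the start of the last one. So $w$ has received a report from the survivor $c$ before $\tau$. At step $\tau$ we have $\rho_{wc}=\rho(a)+j\ge j$.

Also at step $\tau$, each node from $w$ down to the sender of $a$ has exactly one live child, namely the next node toward the receiver of $a$. Hence the pair $(w,j)$ determines the edge of $a$. By the first claim of Lemma 2.5, different bad messages on one edge have disjoint windows. So $(w,j)$ determines $a$. There are at most $1+\rho_{wc}$ possible values of $j$. ∎

#### 2.3.4. The potential

For a view $G$, define the densities
$$F_G=S_G^{1+1/q}\,\big(e_G+2\ln(8S_G)\big)^+,\qquad \tilde F_G=S_G^{1+1/q}\,\big(\tilde e_G+2\ln(8S_G)\big)^+ .$$

**Lemma 2.7.**

*(a) If $G\preceq G'$, then $F_G\le F_{G'}$ and $\tilde F_G\le\tilde F_{G'}$.*

*(b) $\tilde F_G\ge F_G+\frac1{2q}\,|S_G'|\cdot\mathbf 1[S_G\ge\frac14]$.*

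*(c) For $H=(G,g)$, with $\theta$ and $R$ as in (1),*
$$F_G(R(\rho))\,R'(\rho)\ \ge\ \tilde F_H(\rho)+\frac{\ln2}{16}\cdot\mathbf 1\big[S_H(\rho)\ge\tfrac18\text{ and }\theta(\rho)\le\tfrac12\big].$$

*Proof.* Part (a) follows from Lemma 2.2(b).

For (b), we have $\tilde F_G\ge F_G$ because $\tilde e_G\ge e_G$. Where $S_G\ge1/4$, both expressions under the positive parts are non-negative. There
$$\tilde F_G-F_G=S_G^{1/q}\,|S_G'|/q\ge|S_G'|/(2q).$$

For (c), equation (2) gives $S_G(R)^{1+1/q}R'=S_H^{1+1/q}$. By (3), $\tilde e_H\le e_G(R)+1-\theta\le e_G(R)+\ln(1/\theta)$. Since $S_G(R)=S_H/\theta$, it follows that
$$e_G(R)+2\ln(8S_G(R))\ \ge\ \tilde e_H+2\ln(8S_H)+\ln(1/\theta).$$
This proves $F_G(R)R'\ge\tilde F_H$. If $S_H\ge1/8$, the difference is at least $S_H^{1+1/q}\ln(1/\theta)\ge\frac1{16}\ln(1/\theta)$. ∎

For the analysis only, we append *closing updates* to the play. Each visited node $v$ sets $\rho_{vc}\leftarrow\infty$ for its remaining live children, one at a time. No messages are sent, and the monotonicity in Lemma 2.3(a) is preserved.

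For a visited node $v$, a child $c$ and a number $\rho\ge0$, define two views:

- $G_v^\rho$ is the value of $G_v$ just after the first update that leaves $R_v>\rho$;
- $G_{vc}^\rho$ is the value of $G_{vc}$ just before the update that first makes $\rho_{vc}>\rho$.

The closing updates ensure that both exist. The potentials of the node $v$ and of the edge $vc$ are
$$P_v=\int_0^{3D-h_v}F_{G_v^\rho}(\rho)\,d\rho,\qquad P_{vc}=\int_0^{3D-h_c}\tilde F_{G_{vc}^\rho}(\rho)\,d\rho .$$
They are finite, and both ranges of integration contain $[0,2D]$. For an unvisited node $c$, put $P_c=0$.

#### 2.3.5. Paying for an edge

Let $W_{vc}=V_{vc}$, except that the last term of $V_{vc}$ is omitted if $G(a_N)$ is trivial.

Suppose that $v$ sends a trivial view to $c$. Then $G_v$ is trivial and $c$ is the only live child of $v$. At most one child of $v$ is ever its only live child. So the edges that ever carry a trivial view form a path from the root, and
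$$\sum V_{vc}\le\sum W_{vc}+kD.\tag{9}$$

**Lemma 2.8.** *For every child $c$ of a visited node $v$, we have $P_{vc}\ge P_c+W_{vc}/(2q)$.*

*Proof.* If the edge carries no message, the right side is zero. Otherwise consider its chain. The intervals $I_i=[\rho(a_i),\rho(a_{i+1}))$ for $i<N$, together with $I_N=[\rho(a_N),\infty)$, partition $[0,\infty)$. We claim that for $\rho\in I_i$,
$$G_c^\rho\ \preceq\ G(a_i)\ \preceq\ G_{vc}^\rho,\tag{10}$$
where the first relation is asserted only if $c$ is visited.

When $a_i$ is sent, $\rho_{vc}=\rho(a_i)\le\rho$. So $\rho_{vc}$ first exceeds $\rho$ at a later update, which gives the second relation.

For the first relation, let $i<N$. When $c$ sends $b_i$, it holds the view $G(a_i)$, and already $R_c\ge\rho(b_i)=\rho(a_{i+1})>\rho$. So $G_c^\rho\preceq G(a_i)$. For $i=N$, every view $G$ that $c$ ever holds satisfies $G\preceq G(a_N)$. This proves (10).

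By (10) and Lemma 2.7(a,b), for $\rho\in I_i$,
$$\tilde F_{G_{vc}^\rho}(\rho)\ \ge\ F_{G_c^\rho}(\rho)+\frac1{2q}\,|S_{G(a_i)}'(\rho)|\cdot\mathbf 1\big[S_{G(a_i)}(\rho)\ge\tfrac14\big].$$
If $c$ is unvisited, the first term on the right is read as zero.

The last term vanishes for $\rho\ge2D$: either the view is trivial and the derivative is zero, or Lemma 2.2(c) applies. For $i<N$, its integral over $I_i$ is $\operatorname{drop}(b_i)/(2q)$, because $m(b_i)\ge1/4$. If $G(a_N)$ is non-trivial, its supply tends to zero, so the integral over $I_N$ is $(m(a_N)-1/4)^+/(2q)$. Integrating over $[0,3D-h_c]$ proves the lemma. ∎

#### 2.3.6. Paying for a node

**Lemma 2.9.** *For every visited node $v$, we have $P_v\ge\sum_cP_{vc}+\mu_v/(34q)$, where the sum is over the children of $v$.*

*Proof.* Consider an update, possibly a closing one, that raises some $\rho_{vd}$ from $\alpha$ to $\beta\le\infty$. Let $H=(G_v,g)$ be the view $G_{vd}$ before the update, and define $\theta$ and $R$ by (1).

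The increasing function $R$ maps $[\alpha,\beta)$ onto the half-open interval between the old and new values of $R_v$. On the first interval $G_{vd}^{\rho}=H$, and on the second $G_v^{\rho}=G_v$. Also, $\rho\le3D-h_d$ implies $R(\rho)\le1+\rho\le3D-h_v$. So the second interval contributes to $P_v$ at least
$$\int_{[\alpha,\beta)\cap[0,\,3D-h_d]}F_{G_v}(R(\rho))\,R'(\rho)\,d\rho .$$

Different updates give disjoint intervals of values of $R_v$. For each child, the intervals $[\alpha,\beta)$ partition $[0,\infty)$. Summing over the updates, the main term in Lemma 2.7(c) contributes $\sum_cP_{vc}$.

Now suppose that $\mu_v>0$. We bound the contribution of the indicator term in the update at which $v$ merges. Let $d$ be the child that dies, so that $\beta=\infty$, and let $c$ be the survivor. Then $g=(1+\rho_{vc})^{-q}$.

By Lemma 2.6, $v$ has received a report from $c$. If $b$ is the latest one, then $X_{vc}\ge m(b)\ge1/4$ before the update. The same argument gives $X_{vd}\ge1/4$ if $v$ has received a report from $d$. If it has not, then $\rho_{vd}=0$, and $X_{vd}\ge X_{vc}$ by (4). In both cases $S_H(\alpha)\ge1/4$.

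By Lemma 2.2(c), there is $\rho_1\ge\alpha$ with $S_H(\rho_1)=1/4$. Define $\rho_2$ by $1+\rho_2=2^{1/q}(1+\rho_1)$. For $\rho\in[\rho_1,\rho_2]$, Lemma 2.2(a) gives $1/8\le S_H(\rho)\le1/4$, and then Lemma 2.2(c) gives $\rho<2D$. By Lemma 2.2(b), raising the report of $d$ from $\alpha$ to $\rho$ does not decrease the mass of $c$, so
$$(1-\theta)\,S_{G_v}(R)=S_{(G_v,\,(1+\rho)^{-q})}(\rho_{vc})\ \ge\ \tfrac14\ \ge\ S_H(\rho)=\theta\,S_{G_v}(R).$$
Thus $\theta(\rho)\le1/2$, which is equivalent to $\rho\ge\rho_{vc}$.

The indicator therefore equals one on $[\rho_1,\rho_2]$, and its term contributes at least
$$\frac{\ln2}{16}\,(2^{1/q}-1)(1+\rho_1)\ \ge\ \frac{(\ln2)^2}{16\,q}\,(1+\rho_{vc})\ \ge\ \frac{\mu_v}{34\,q}.$$
The last inequality uses Lemma 2.6. ∎

#### 2.3.7. Putting it together

*Proof of Theorem 2.1.* Sum Lemma 2.9 over the visited nodes and apply Lemma 2.8. All node potentials except $P_r$ cancel. Since $\sum_v\mu_v=\sum B_{vc}$, we obtain
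$$\frac1{2q}\sum W_{vc}+\frac1{34q}\sum B_{vc}\ \le\ P_r=3D\cdot k^{1+1/q}\cdot2\ln(8k)\ \le\ 9\,kDq .$$
No edge carries more up messages than down messages. By Lemma 2.4 and (9), the cost is at most
$$2(n-1)+16kD+16\sum W_{vc}+2\sum B_{vc}\ \le\ 2(n-1)+16kD+68q\cdot9kDq .$$
This is at most $2(n-1)+620\,kDq^2$. The bound holds for every finite play, so there is no infinite play. ∎

## 3. Derivation of Algorithm and Potential Function

### 3.1. The regularizer

Suppose that a coordinator knew the explored part of the tree. As in [CM26], it could route mass $k$ from the root to the unvisited nodes so as to minimize $\sum_u y_u^{1+1/q}$, where $y_u$ is the mass on the edge above $u$. This is a deformation of the multiscale entropy used in [BCLL19, BCR22], since $q(y^{1+1/q}-y)\to y\ln y$ as $q\to\infty$.

The minimum cost of routing mass $y$ through the subtree of $v$ is $R_v\,y^{1+1/q}$. Here $R_v=0$ at an unvisited node, and $R_v^{-q}=\sum_c(1+R_c)^{-q}$ otherwise. The optimal split among the children is (4). The rest of the tree affects $v$ only through one number per ancestor, the total conductance of the branches that leave the path there. These numbers form the view, and $S_G(\rho)$ is the optimal mass of a subtree with resistance $\rho$.

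A subtree that holds its whole supply function can release tokens as it grows, without consulting its ancestors. An exhausted subtree has infinite resistance, in analogy with the deadend step of [BCR22].

### 3.2. Charging movement under outdated information

When a resistance grows by $d\rho$, mass $|S'|\,d\rho$ leaves across the edge above it. The direct estimate $|S'|\le qS/(1+\rho)$ loses a factor $\log D$ when summed along a path.

The elasticity term of $F$ avoids this loss. It is proportional to $\rho\,|S'|$, up to the factor $S^{1/q}$, so moving up one edge increases it by about the cost of that edge. At a branching node the elasticity can fall by up to $1-\theta$, and the term $\ln S$ makes up for this. It has the role of the weighted depth potential in [BCLL19, BCR22]. The inequality $1-\theta\le\ln(1/\theta)$ is used for the same purpose in [CM26].

The two ends of an edge record the same growth at different times and under different views. By (10), the lower end uses the older view. By Lemma 2.7(a), the older view has the smaller density. So a delay can only add slack to the inequality between child and parent, and no error accumulates with depth.

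### 3.3. Thresholds and merges

To stop a token from oscillating, we would like it to enter a subtree only at excess below $1/4$, and to leave only at excess at least $1/2$. With two live children these demands are compatible, because $1/4+1/4=1/2$. With one live child they are not. The second clause of the up rule lets a token continue upward along such a path when a drop in mass has already paid for its move.

The remaining conflicts arise when two paths are joined by the death of a branch. Merges also need separate care in [BCR22], where they are handled by revised weights. Here the reports are capped so that a branch that has reported keeps mass at least $1/4$ until it dies. Its death then releases enough potential to pay for the surviving path. The coefficient $2$ of $\ln(8S)$ provides this reserve.

## 4. Reductions and Applications

### 4.1. Asynchronous exploration

Agents may overtake one another, and they do not write on arrival. We therefore have to simulate the queues.

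**Lemma 4.1.** *A valid token strategy of cost at most $M$ yields an asynchronous whiteboard algorithm that makes at most $M$ moves. An agent halts only at the root, and only after all nodes have been visited.*

*Proof.* The whiteboard of $v$ stores the state of processor $v$. The first agent activated at a non-root node arrives from its parent, which identifies the parent edge.

An agent that moves from $u$ to $v$ carries the list of all messages sent from $u$ to $v$ so far, including the one for its own move. For each neighbor $u$, the whiteboard of $v$ keeps the longest such list it has seen, and the number of messages from $u$ it has processed.

Consider the $j$-th activation at $v$ of an agent that has come from $u$. These $j$ activations follow $j$ distinct crossings of the edge, so one of the agents carried a list of length at least $j$. The $j$-th message from $u$ is therefore available. The activated agent executes the step in which $v$ receives this message, and leaves along the edge that the strategy chooses.

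The first activation of each agent is executed as a delivery from the input queue. An agent halts when its step retires a token.

Every schedule thus produces a legal play, with one move for each token sent. Validity gives the claim about halting. ∎

### 4.2. Synchronous exploration

*Proof of Theorem 1.1.* The asynchronous claim is Lemma 4.1. In the synchronous model, we let each round simulate one activation of every agent that has not halted, in order of identifiers.

On arrival at a node, each agent writes the round number, its identifier, its arrival edge and its message list. It then reads the whiteboard. These records determine all steps of the node up to and including those of the current round. So all agents at the node compute the same sequence of steps, and each learns its next move. One initial round is spent writing at the root.

Each simulated round before the first halt contains $k$ moves, so there are at most $M/k$ such rounds. By validity, all moves after the first halt go upward. All agents therefore halt within $D+2$ further rounds. ∎

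### 4.3. Optimality

**Theorem 4.2** (Cosson and Massoulié [CM25]). *Suppose that a deterministic algorithm for $k$ agents with unrestricted communication visits all nodes of every tree within $c(k)(n+kD)$ moves, under every asynchronous schedule. Then $c(k)=\Omega(\log^2k)$.*

*Proof of Theorem 1.3.* The upper bounds follow from Theorems 1.1 and 2.1. Agents with unrestricted communication can simulate whiteboards, so Theorem 4.2 gives the matching lower bound. ∎

Theorem 4.2 also rules out a guarantee of the form $2n+o(\log^2k)\cdot kD$, so our additive term has optimal order.

Our bound needs no fairness assumption on the schedule. It therefore holds if up to $k-1$ agents crash between activations. The remaining agents complete the exploration and return to the root.

## 5. Conclusion

Whiteboards suffice to explore a tree in $2n+O(kD\log^2k)$ asynchronous moves, and unrestricted communication can improve the additive term by at most a constant factor. For synchronous agents, the whiteboard ratio drops from $O(k/\log k)$ to $O(\log^2k)$. We do not claim that this synchronous bound is tight.

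Our agents carry views with up to $D$ entries, as well as message histories. It remains open whether polylogarithmic memory is enough. More generally, the analysis tolerates arbitrary delays because its potential is monotone in the information held. Other regularized online algorithms with this property may also admit distributed implementations.

## References

[BCGX11] P. Brass, F. Cabrera-Mora, A. Gasparri and J. Xiao. Multirobot tree and graph exploration. *IEEE Transactions on Robotics*, 2011.

[BCLL19] S. Bubeck, M. B. Cohen, J. R. Lee and Y. T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. *SODA*, 2019.

[BCR22] S. Bubeck, C. Coester and Y. Rabani. Shortest paths without a map, but with an entropic regularizer. *FOCS*, 2022. arXiv:2202.04551.

[BCR23] S. Bubeck, C. Coester and Y. Rabani. The randomized $k$-server conjecture is false! *STOC*, 2023.

[Ber82] D. P. Bertsekas. Distributed dynamic programming. *IEEE Transactions on Automatic Control*, 1982.

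[CM24] R. Cosson and L. Massoulié. Collective tree exploration via potential function method. *ITCS*, 2024. arXiv:2311.01354.

[CM25] R. Cosson and L. Massoulié. Asynchronous collective tree exploration: Communication meets randomness. arXiv:2507.15658.

[CM26] R. Cosson and L. Massoulié. Polylogarithmic collective tree exploration. arXiv:2609.26789.

[CMV23] R. Cosson, L. Massoulié and L. Viennot. Efficient collaborative tree exploration with breadth-first depth-next. *DISC*, 2023.

[Cos24] R. Cosson. Breaking the $k/\log k$ barrier in collective tree exploration via tree-mining. *SODA*, 2024. arXiv:2309.07011.

[DDKPU15] D. Dereniowski, Y. Disser, A. Kosowski, D. Pająk and P. Uznański. Fast collaborative graph exploration. *Information and Computation*, 2015.

[DLS07] M. Dynia, J. Łopuszański and C. Schindelhauer. Why robots need maps. *SIROCCO*, 2007.

[FGKP06] P. Fraigniaud, L. Gąsieniec, D. R. Kowalski and A. Pelc. Collective tree exploration. *Networks*, 2006. Preliminary version in *LATIN*, 2004.
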